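# Lagrangian concordance is nowhere symmetric and nowhere antisymmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chantraine found a Lagrangian concordance from the standard Legendrian unknot that cannot be reversed. We show that every Legendrian knot has irreversible concordances to infinitely many hyperbolic knots, and also has concordances both to and from infinitely many hyperbolic knots. In particular, there are nontrivial knots that are Lagrangian concordant both to and from the standard unknot, which answers a question of Cornwell, Ng and Sivek. We also show that Lagrangian slice knots realise every finite preorder.

## 1. Introduction

For Legendrian knots in $(\mathbb R^3,\ker(dz-y\,dx))$, write $\Lambda\prec\Lambda'$ if there is a Lagrangian concordance in the symplectisation with negative end $\Lambda$ and positive end $\Lambda'$. This is a preorder on Legendrian isotopy classes. Let $U$ be the unknot with $tb=-1$, and call $\Lambda$ *Lagrangian slice* if $U\prec\Lambda$.

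### Previous results

*Symmetry.* Chantraine [Ch] found a Legendrian $m(9_{46})$ knot $\Lambda$ with $U\prec\Lambda\not\prec U$. Baldwin and Sivek [BS] gave infinitely many irreversible concordances starting from stabilised unknots. Cornwell, Ng and Sivek [CNS] gave infinitely many starting from $U$. Further obstructions appear in [CDGG, Pa].

*Antisymmetry.* Using an approximation theorem of Dimitroglou Rizell [DR], Dimitroglou Rizell and Golovko [DG1] found distinct, heavily stabilised knots that are concordant in both directions. Guadagni [Gu] made one such pair explicit. Satellites of these pairs give fillable examples [DG2]. Their fillings have positive genus, and the genus zero case is left open in [DG2].

*The unknot.* Chantraine's theorem raises the question, posed in [CNS], whether any nontrivial knot satisfies $U\prec\Lambda\prec U$. The previous results are obstructions. Such a knot has exactly one normal ruling and no decomposable concordance to $U$ [CNS]. It is doubly slice [CL], and it is not a 3-braid closure [Wu].

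### New results

**Theorem A.** For every Legendrian knot $\Lambda$, infinitely many hyperbolic knot types have a Legendrian representative $\Lambda'$ with $\Lambda\prec\Lambda'\prec\Lambda$. In particular, infinitely many nontrivial knots satisfy $U\prec\Lambda'\prec U$.

**Theorem B.** For every Legendrian knot $\Lambda$, infinitely many hyperbolic knot types have a Legendrian representative $\Lambda'$ with $\Lambda\prec\Lambda'$ and $\Lambda'\not\prec\Lambda$.

**Theorem C.** Let $(Q,\le)$ be a finite preordered set, or more generally a countable one in which only finitely many equivalence classes lie below each element. There are Lagrangian slice knots $\Lambda_x$, $x\in Q$, of pairwise distinct hyperbolic knot types, such that
$$\Lambda_x\prec\Lambda_y\iff x\le y .$$

Theorem B extends Chantraine's non-symmetry from the unknot to every knot. Theorem C extends it from the two-element chain to every finite preorder. Theorem A shows that no invariant with values in a partially ordered set, monotone under $\prec$, can characterise any Legendrian knot.

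To prove Theorem A, we place $\Lambda$ in $S^1\times S^2$ and recover $S^3$ by Legendrian surgery on another knot. Such presentations were used for Lagrangian discs by Yasui and by Conway, Etnyre and Tosun; see [CET]. We then keep $\Lambda$ fixed and move the surgery curve along a concordance. The stabilisations needed for flexibility all fall on the surgery curve, and the surgery yields the standard $S^3$ regardless of them. The proof does not bound the crossing numbers of the examples.

We pass freely between $\mathbb R^3$ and the standard $S^3$. This is harmless: the projection of a concordance to $S^3$ misses a point, and the complement of a point is contactomorphic to $\mathbb R^3$.

## 2. Symplectic tubes around smooth concordances

Let $(Y,\alpha)$ be a closed contact 3-manifold and let $O\subset Y$ be open. Put $X=\mathbb R_t\times Y$, $\lambda=e^t\alpha$ and $\omega=d\lambda$.

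A *tube over $O$* consists of:

- a compact solid torus $N\subset O$;
- a primitive $\lambda'$ of $\omega$ on $X$, equal to $\lambda$ outside a compact set;
- an embedding $\Phi:\mathbb R\times N\to\mathbb R\times O$ with $\Phi^*\lambda'=\lambda$, such that
$$\Phi(t,y)=(t,y)\ \text{ for }t\ll0,\qquad \Phi(t,y)=(t+k(y),\psi(y))\ \text{ for }t\gg0 .$$

The map $\psi:N\to O$ is then a contact embedding. We call it the *transport map*.

**Proposition 2.1.** Let $\gamma_-,\gamma_+\subset O$ be knots that are smoothly concordant in $\mathbb R\times O$, with open neighbourhoods $V_\pm\subset O$. There is a tube over $O$ with $N\subset V_-$ and $\psi(N)\subset V_+$, such that the core of $N$ is isotopic to $\gamma_-$ in $V_-$ and the core of $\psi(N)$ is isotopic to $\gamma_+$ in $V_+$.

This is a variant of the approximation theorem of [DR], which treats totally real concordances. We give a direct proof of the form we need.

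*Proof.* Parametrise the concordance by $\iota:\mathbb R\times S^1\to X$, with $\iota(s,\theta)=(s,\gamma_\pm(\theta))$ for $\pm s\gg0$. Write $\iota^*\omega=h\,ds\wedge d\theta$.

Steps 1 and 2 change the annulus by arbitrarily $C^0$-small isotopies through annuli with cylindrical ends. It therefore stays in $\mathbb R\times O$, and its ends move by isotopies in $V_\pm$. We keep the notation $\iota,\gamma_\pm,h$ after each change.

**Step 1: a positive transverse field.** Consider vector fields $\nu$ along $\iota$ which, on each end, are independent of $s$ and tangent to $Y$. Call $\nu$ *positive* if $\omega(\partial_s\iota,\nu)>0$. Positive fields exist by a partition of unity, using the Reeb field on the ends. We will arrange that some positive field is nowhere tangent to the annulus.

A generic positive $\nu$ is tangent to the annulus at only finitely many points $p_j=(s_j,\theta_j)$, with the $\theta_j$ distinct. Positivity forces $h(p_j)\ne0$. Using a product metric, put
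$$E(s,\theta,u)=\exp_{\iota(s,\theta)}(u\nu),\qquad w=\omega(\partial_sE,\partial_uE).$$
Then $w>0$ for small $|u|$.

Fix $j$ and let $\kappa=\pm1$ be the sign of $h(p_j)$. Choose $\chi(s)\ge0$, vanishing on a neighbourhood of $(-\infty,s_j]$ and constant for large $s$, such that
$$\kappa h(s,\theta_j)+\chi(s)\,w(s,\theta_j,0)>0\qquad\text{for all } s\ge s_j .$$
Choose a $C^0$-small function $b(\theta)$, supported near $\theta_j$, with $b(\theta_j)=0$ and $b'(\theta_j)=\kappa$. Replace $\iota$ by $E(s,\theta,\chi(s)b(\theta))$ and $\nu$ by $\partial_uE$.

Since $\nu$ is nowhere tangent on the support of $\chi b$, the new map is an embedding. The new field is positive and has the same tangency points. On the ray $[s_j,\infty)\times\{\theta_j\}$, the function $h$ has become $h+\kappa\chi w$, which does not vanish.

Do this for every $j$. The rays then have disjoint closed half-strip neighbourhoods $R_j$ on which $h\neq0$. Push the zero of the normal component of $\nu$ along each ray out to $s=+\infty$. This gives a nowhere tangent field $\nu_1$, of the required form on the ends, equal to $\nu$ outside the $R_j$ and near their boundaries. On the $R_j$ replace it by
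$$\nu_1+\frac{\omega(\partial_s\iota,\nu-\nu_1)}{h}\,\partial_\theta\iota .$$
The resulting field is positive and nowhere tangent.

**Step 2: corrugation.** Define $E$ and $w$ using this field. For small $\epsilon>0$, the map $E$ embeds $\mathbb R\times S^1\times[-\epsilon,\epsilon]$, and $w>0$ there. The function $q=\omega(\partial_sE,\partial_\theta E)/w$ is independent of $s$ on each end, so it is $C^1$-bounded.

Replace $\iota$ by $E(s,\theta,\epsilon\sin m\theta)$ for a large integer $m$. Then
$$h=\epsilon m\,w\,F,\qquad F=\cos m\theta+\frac{q(s,\theta,\epsilon\sin m\theta)}{\epsilon m}.$$
At a zero of $F$ we have $\cos m\theta=O(1/m)$, so $\partial_\theta F=-m\sin m\theta+O(1)\ne0$. Thus $h$ vanishes simply along finitely many disjoint graphs $\theta=\vartheta_i(s)$, each constant on the ends.

Reparametrise the circles $\{s\}\times S^1$, independently of $s$ on each end, so that these graphs become vertical. Now
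$$h(s,\theta)=g(\theta)\,a(s,\theta),$$
where $a>0$ is smooth and $a=e^sa_\pm(\theta)$ for $\pm s\gg0$.

**Step 3: a Liouville field tangent to the annulus.** Put
$$A(s,\theta)=\int_{-\infty}^s a(s',\theta)\,ds',\qquad v=\frac Aa\,\partial_s .$$
The contraction of $\iota^*\omega$ with $v$ is $gA\,d\theta$, which is a primitive of $\iota^*\omega$. We have $v=\partial_s$ for $s\ll0$. For $s\gg0$ we have $v=(1+e^{-s}c(\theta))\partial_s$ for some function $c$.

Consider the section $\eta=\omega(\iota_*v,\cdot)-\lambda$ of $T^*X$ along the annulus. It is zero for $s\ll0$ and equals $c(\theta)\alpha$ for $s\gg0$. Its pullback to the annulus is closed and vanishes on the negative end, so it is exact. Its primitive is independent of $s$ on the positive end.

Hence there is a function $f$ on $X$ with $df=\eta$ along the annulus, with $f=0$ for $t\ll0$, and with $f$ independent of $t$ for $t\gg0$. The Liouville field of $\lambda+df$ equals $\iota_*v$ along the annulus.

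We now correct this form at the positive end. Define $X_H$ by $\omega(X_H,\cdot)=dH$. Where $\partial_tf=0$ we have $\lambda(X_f)=-df(\partial_t)=0$. Therefore $\mathcal L_{X_f}\lambda=df$ and $\mathcal L_{X_f}df=0$ there.

Let $\rho$ be a cutoff equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For large $T$, let $G$ be the time-one map of the Hamiltonian $\rho(t-T)f$. Its vector field is supported in $\{t\ge T\}$ and has size $O(e^{-t})$. So $G$ is globally defined, keeps the annulus in $\mathbb R\times O$, and is asymptotic to the identity as $t\to\infty$. It satisfies $G^*\lambda=\lambda+df$ for $|t|$ large. Hence
$$\lambda'=(G^{-1})^*(\lambda+df)$$
is a primitive of $\omega$ equal to $\lambda$ outside a compact set.

The curves $G(\iota(\mathbb R\times\{\theta\}))$ are trajectories of the Liouville flow $\phi^\tau$ of $\lambda'$. They start over $\gamma_-(\theta)$ and run to $t=+\infty$. They are eventually vertical, and they end over $\gamma_+(\theta)$ because $G$ is asymptotic to the identity.

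For large $T'$, set $\Phi(t,y)=\phi^{t+T'}(-T',y)$. This is an embedding with $\Phi^*\lambda'=\lambda$. Let $N$ be a sufficiently thin tubular neighbourhood of $\gamma_-$. By compactness, the trajectories starting over $N$ stay in $\mathbb R\times O$ and enter the positive end over $V_+$ in bounded time. So $\Phi|_{\mathbb R\times N}$ is the required tube. ∎

## 3. Surgery along a tube

We use two classical results.

**(E)** Legendrian surgery corresponds to attaching a Weinstein handle and preserves fillability. A fillable contact structure on $S^3$ is standard. Every coorientation-preserving contactomorphism of the standard $S^3$ is contact isotopic to the identity. See [El, Ge].

**(G)** (Gromov, McDuff; see [MS, Theorem 9.4.2].) Let $W$ be a connected exact symplectic 4-manifold. Suppose the complement of a compact set in $W$ is symplectically identified with the complement of a ball in $\mathbb C^2$. Then there is a symplectomorphism $W\to\mathbb C^2$ that agrees with this identification outside a compact set.

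From now on, $Y=S^1\times S^2$ with its standard contact structure, the boundary of the Weinstein domain $S^1\times B^3$. Let $\beta_0=S^1\times\{pt\}$ and $S=\{pt\}\times S^2$. Place the given knot $\Lambda$ in the interior of a closed Darboux ball $B$ disjoint from $\beta_0\cup S$. Put $O=Y\setminus\Lambda$.

Call a Legendrian knot $L\subset O$ *admissible* if it is smoothly isotopic to $\beta_0$ in $Y$. The isotopy may cross $\Lambda$.

Every integral surgery on $\beta_0$ gives $S^3$. By (E), Legendrian surgery on an admissible $L$ therefore gives a manifold $Y(L)$ contactomorphic to the standard $S^3$. In it, $\Lambda$ becomes a Legendrian knot $\Lambda_L$, well defined up to Legendrian isotopy.

If $L$ misses $B$, then $B$ survives as a Darboux ball of $Y(L)$. All Darboux balls are contact isotopic [Ge, §2.6], so
$$L\cap B=\emptyset\quad\Longrightarrow\quad\Lambda_L=\Lambda. \tag{1}$$

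**Proposition 3.1.** Given a tube over $O$, let $L\subset\operatorname{int}N$ be a Legendrian knot such that $L$ and $\psi(L)$ are admissible. Then $\Lambda_L\prec\Lambda_{\psi(L)}$.

*Proof.* Let $N'$ be the result of Legendrian surgery on $L$ inside $N$. Give it a contact form $\alpha'$ equal to $\alpha$ near the boundary. Remove $\Phi(\mathbb R\times\operatorname{int}N)$ from $(X,\lambda')$ and glue in $(\mathbb R\times N',e^t\alpha')$ using $\Phi$.

Since $\Phi^*\lambda'=\lambda$, the 1-forms match, and we obtain an exact symplectic manifold $W$. Outside a compact set, $W$ is the union of a negative half-symplectisation of $Y(L)$ and a positive half-symplectisation of $Y(\psi(L))$. The Lagrangian cylinder $\mathbb R\times\Lambda$ misses the tube. It therefore survives in $W$, and it is cylindrical over $\Lambda_L$ and $\Lambda_{\psi(L)}$ at the two ends.

Both contact manifolds are the standard $S^3$, whose symplectisation is $\mathbb C^2\setminus\{0\}$. Thus the negative end of $W$ is identified with a punctured neighbourhood of $0$, and the positive end with a neighbourhood of infinity. Add the missing point to obtain an exact symplectic manifold $\overline W$.

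By (G), there is a symplectomorphism $\Psi:\overline W\to\mathbb C^2$ that is the given identification near infinity. Near the added point, $\Psi$ is a germ of symplectic embedding $(\mathbb C^2,0)\to\mathbb C^2$. Every such germ is the germ of a compactly supported Hamiltonian diffeomorphism. Composing with the inverse of that diffeomorphism, we may assume that $\Psi$ is also the given identification near $0$.

Now $\Psi(\mathbb R\times\Lambda)\subset\mathbb C^2\setminus\{0\}$ is a Lagrangian concordance from $\Lambda_L$ to $\Lambda_{\psi(L)}$. ∎

## 4. Proof of Theorem A

The first lemma is the concordance light bulb trick of Yildiz [Yi] and Davis–Nagel–Park–Ray [DNPR].

**Lemma 4.1.** A knot $\beta\subset O$ that is homotopic to $\beta_0$ in $O$ is smoothly concordant to $\beta_0$ in $\mathbb R\times O$.

*Proof.* The trace of a generic homotopy from $\beta_0$ to $\beta$ is an immersed annulus with finitely many transverse double points $x_j$. Choose distinct levels $t_j\ll0$. The spheres $S_j=\{t_j\}\times S$ are disjoint, lie in $\mathbb R\times O$, and each meets the annulus transversely in one point.

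Choose disjoint arcs on the annulus, the $j$th running from $x_j$, along one of its two sheets, to the intersection point with $S_j$. Tube the other sheet at $x_j$ to $S_j$ along this arc. This removes all double points. The surface is still an annulus, since we have only taken connected sums with spheres. ∎

Following Myers, call a compact connected orientable 3-manifold *excellent* if it is Haken, boundary-irreducible and not a ball, and every properly embedded incompressible surface of Euler characteristic zero is boundary-parallel. We use the following results.

**(M1)** [My, Theorem 1.1] In a compact connected orientable 3-manifold without spherical boundary components, every nonempty compact proper 1-submanifold is homotopic rel boundary to one with excellent exterior.

**(M2)** [My, Lemma 2.1] Suppose that cutting $M$ along a compact proper two-sided surface gives an excellent manifold $M'$. Suppose each component of the surface has negative Euler characteristic, and that its copies in $\partial M'$ and their complement in $\partial M'$ are incompressible in $M'$. Then $M$ is excellent.

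**(T)** (Thurston [Th].) An excellent manifold whose boundary is a nonempty union of tori has a finite-volume hyperbolic interior. Dehn fillings of any chosen cusps of such a manifold are hyperbolic, once finitely many slopes on each cusp are excluded. Their volumes are strictly smaller than the original volume and converge to it as the slopes tend to infinity.

**Lemma 4.2.** There is a knot $\beta\subset O$ such that:

1. $\beta$ is isotopic to $\beta_0$ in $Y$;
2. $\beta$ is homotopic to $\beta_0$ in $O$;
3. $Y\setminus(\Lambda\cup\beta)$ is hyperbolic.

*Proof.* In the exterior of $\Lambda\cup\beta_0$, take two parallel arcs joining the two boundary tori. By (M1), they are homotopic rel endpoints to disjoint arcs $a_1,a_2$ whose exterior $M'$ is excellent.

Join slightly enlarged meridian discs of $\Lambda$ and $\beta_0$ by a thin band along $a_i$. This gives disjoint discs $D_1,D_2$, each meeting $\Lambda$ once and $\beta_0$ once. Let $M$ be the exterior of $\Lambda\cup\beta_0\cup\partial D_1\cup\partial D_2$.

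The discs meet $M$ in two pairs of pants, and cutting along these gives $M'$. The surface $\partial M'$ is thereby divided into four pairs of pants and six annuli. No piece is a disc, so every piece is $\pi_1$-injective in $\partial M'$, and hence in $M'$. By (M2) and (T), $M$ is hyperbolic.

Obtain $\beta$ from $\beta_0$ by making it wind $n$ times around $\Lambda$ inside a thin product neighbourhood of $D_1$, and $\pm n$ times inside one of $D_2$. If we ignore $\Lambda$, each inserted piece is a one-strand braid. This proves (1).

In $O$, the two changes insert powers of a meridian of $\Lambda$, joined to $\beta_0$ along $a_1$ and $a_2$. These arcs are homotopic rel endpoints to parallel arcs. So for one choice of the sign the two insertions cancel up to homotopy. This proves (2).

Finally, the exterior of $\Lambda\cup\beta$ is obtained from $M$ by Dehn filling the two cusps $\partial D_i$ with slopes $\pm1/n$, relative to the disc framings. By (T), (3) holds for large $n$. ∎

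*Proof of Theorem A.* Take $\beta$ from Lemma 4.2. By Lemma 4.1 it is smoothly concordant to $\beta_0$ in $\mathbb R\times O$. We apply Proposition 2.1 twice.

First use a concordance from $\beta$ to $\beta_0$, with $V_-=O$ and $V_+=Y\setminus B$. This gives a tube with transport map $\psi_2:N_2\to Y\setminus B$.

Then use a concordance from $\beta_0$ to the core of $N_2$, with $V_-=Y\setminus B$ and $V_+=\operatorname{int}N_2$. This gives a tube with $N_1\subset Y\setminus B$ and transport map $\psi_1:N_1\to\operatorname{int}N_2$.

Let $L\subset\operatorname{int}N_1$ be any Legendrian knot isotopic in $N_1$ to the core. The knots $L$, $\psi_1(L)$ and $\psi_2\psi_1(L)$ are smoothly isotopic in $O$ to $\beta_0$, $\beta$ and $\beta_0$ respectively. All three are admissible, and the first and last miss $B$. Proposition 3.1 and (1) give
$$\Lambda=\Lambda_L\ \prec\ \Lambda_{\psi_1(L)}\ \prec\ \Lambda_{\psi_2\psi_1(L)}=\Lambda .$$

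The complement of $\Lambda_{\psi_1(L)}$ in $S^3$ is a Dehn filling of the hyperbolic manifold $Y\setminus(\Lambda\cup\beta)$ along $\beta$. The slope is the contact framing of $\psi_1(L)$ minus one. Stabilising $L$ inside $N_1$ lowers this framing by one each time, so infinitely many slopes occur. By (T), all but finitely many of the resulting knots are hyperbolic, and they have infinitely many different volumes. ∎

The construction has a by-product. Mark and Tosun [MT] proved that no Brieskorn homology sphere, with its standard orientation, is a contact type hypersurface in $\mathbb C^2$. Other homology spheres behave differently.

**Corollary 4.3.** Infinitely many hyperbolic integer homology spheres embed in $\mathbb C^2$ as contact type hypersurfaces bounding contractible Weinstein domains.

*Proof.* Omit $\Lambda$, so that $O=Y$. By (M1) and (T), choose a hyperbolic knot $\beta$ homotopic to $\beta_0$. Lemma 4.1 and Proposition 2.1 give a tube from $\beta$ to $\beta_0$.

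For a Legendrian $L\subset\operatorname{int}N$ isotopic to the core, build $W$ as in Proposition 3.1. Its positive end is that of $\mathbb C^2$. Replace its negative end by the contractible Weinstein domain obtained from $S^1\times B^3$ by attaching a handle along $L$. By (G), the result is $\mathbb C^2$. Stabilising $L$ and applying (T) gives infinitely many hyperbolic boundaries $Y(L)$. ∎

## 5. Proof of Theorem B

### Fronts

We write fronts as words read from left to right, with strands numbered from the top. The letters $l_i$, $r_i$, $\sigma_i$ denote a left cusp, a right cusp and a crossing in positions $i,i+1$. Equality means Legendrian isotopy. Besides planar isotopy, we use the Reidemeister moves
$$l_i\sigma_{i+1}r_i=1,\qquad l_i\sigma_{i+1}\sigma_i=l_{i+1},\qquad l_{i+1}\sigma_i\sigma_{i+1}=l_i,\qquad \sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1}$$
and their reflections.

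Legendrian isotopies, births of a split copy of $U$, and *saddles* $r_il_i\to1$ are realised by exact Lagrangian cobordisms, going upwards [EHK]. After an isotopy, any two components of a link can be joined by a saddle.

### Linearised contact homology

We work over $\mathbb F_2$. The Chekanov–Eliashberg algebra of a front is generated by its crossings and right cusps [Ng]. Given an integer Maslov potential, right cusps have degree $1$. The degree of a crossing is the potential of the descending strand minus that of the ascending strand.

Augmentations are ungraded unless called graded. Write $LCH_\varepsilon$ for linearised cohomology. We use three facts.

**(L1)** A front with a normal ruling has an augmentation. A graded ruling gives a graded augmentation [Fu, Le].

**(L2)** Augmentations of disjoint links $K$ and $K'$ extend by zero on mixed chords to an augmentation of $K\cup K'$. The linearised complex of $K'$ is then a direct summand of that of $K\cup K'$. Indeed, every word in the differential of a mixed chord contains a mixed chord, and every additional word in the differential of a pure chord contains at least two. This is Mishachev's link splitting; see [Ng].

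**(L3)** [CDGG, Theorem 1.1 and §1.1.1] Let $\Sigma$ be an exact Lagrangian cobordism from $K_-$ to $K_+$. An augmentation $\varepsilon_-$ of $K_-$ induces an augmentation $\varepsilon_+$ of $K_+$, and there is an exact sequence
$$H_*(\Sigma,K_-)\to LCH_{\varepsilon_-}(K_-)\to LCH_{\varepsilon_+}(K_+).$$
Suppose $\Sigma$ has a Maslov potential and $\varepsilon_-$ is graded. Then $\varepsilon_+$ is graded, and the sequence reads $H_{2-d}\to LCH^d\to LCH^d$.

Let $\operatorname{rk}(\Lambda)$ be the largest value of $\dim LCH_\varepsilon(\Lambda)$ over all augmentations, or $0$ if there are none. This number is finite, and (L3) gives
$$\Lambda\prec\Lambda'\quad\Longrightarrow\quad\operatorname{rk}(\Lambda)\le\operatorname{rk}(\Lambda'). \tag{2}$$

### A slice pattern

Consider the two-strand pattern in $J^1S^1$
$$P=l_3\;\sigma_2\sigma_1^2\sigma_2\;\sigma_2\sigma_3^2\sigma_2\;r_1 .$$
For a Legendrian knot $J$, the satellite $P(J)$ lies in a standard neighbourhood of $J$. Its front is obtained by inserting $P$ into two vertically shifted copies of the front of $J$. The pattern is modelled on the two ways of pinching Chantraine's knot.

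**Lemma 5.1.** The satellite $P(J)$ is a knot. Up to isotopies within the neighbourhood of $J$:

(a) it is obtained from the empty link by two births and one saddle, which together form a disc;

(b) it is obtained by one saddle from a link $J^{(1)}\cup J^{(2)}$, where each component separately is Legendrian isotopic to $J$ within the neighbourhood.

*Proof.* The braid in $P$ is pure. So $P$ joins its two incoming strands to each other, and likewise its two outgoing strands. Hence $P(J)$ is connected.

(a) The pattern $P$ is obtained by a saddle from the cyclic word $r_1l_1P$, which is the closed front $l_1Pr_1$. The second and third moves listed above, and their reflections, give
$$l_1l_3\,\sigma_2\sigma_1^2\sigma_2=l_1l_3,\qquad \sigma_2\sigma_3^2\sigma_2\,r_3r_1=r_3r_1. \tag{3}$$
Since $r_1r_1=r_3r_1$, we get $l_1Pr_1=l_1l_3r_3r_1$. This is the standard two-component unlink in a ball.

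(b) One saddle turns $\sigma_1$ into $\sigma_1^2$. To see this, write
$$\sigma_1=(l_1\sigma_2r_1)\,\sigma_1\,(l_1\sigma_2r_1)=l_1\sigma_2\sigma_3\,(r_1l_1)\,\sigma_2r_1 .$$
The saddle turns this into
$$l_1\sigma_2\sigma_3\sigma_2r_1=l_1\sigma_3\sigma_2\sigma_3r_1=\sigma_1(l_1\sigma_2r_1)\sigma_1=\sigma_1^2 .$$
So $P$ is obtained by one saddle from
$$P'=l_3\;\sigma_2\sigma_1\sigma_2\;\sigma_2\sigma_3^2\sigma_2\;r_1 .$$
In $P'$, the top incoming strand meets no cusp and leaves on top. It closes up to a copy of the core. Deleting it leaves $l_2\sigma_1\sigma_2^2r_1=l_1\sigma_2r_1=1$, which is also a copy of the core. ∎

The next lemma lets us treat knots that have no augmentation.

**Lemma 5.2.** For every Legendrian knot $\Lambda$ there is a Legendrian link $J_0$ in its complement, possibly empty, such that both $J_0$ and $\Lambda\cup J_0$ have normal rulings.

*Proof.* Put $\Lambda$ in plat position. We build a ruling that pairs positions $2i-1$ and $2i$. Switch at every crossing of even index. These switches are normal, because the two ruling discs involved are disjoint.

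At a crossing of odd index, renumber its two strands as $1,2$, and replace $\sigma_1$ by
$$l_3l_5\;\underline{\sigma_4}\;\underline{\sigma_2}\,\sigma_2\;\sigma_1\;\underline{\sigma_3}\,\sigma_3\;\sigma_2\,\underline{\sigma_2}\;\underline{\sigma_4}\;r_5r_3 .$$
Deleting the new strands recovers $\sigma_1$. The new strands form the closed front $l_1l_3\sigma_2\sigma_1^2\sigma_2r_3r_1$, which is a standard unlink by (3).

Switch at the underlined crossings. The four unswitched crossings change the pairing of the first four positions as follows:
$$(12)(34)\to(13)(24)\to(14)(23)\to(13)(24)\to(12)(34).$$
Paired strands never cross. The switch $\underline{\sigma_3}$ involves nested discs, and the other switches involve disjoint discs. So this is a normal ruling.

Let $J_0$ be the union of the added fronts. It is a standard unlink, so it also has a ruling. ∎

*Proof of Theorem B.* Take $J_0$ from Lemma 5.2. Let $T_p$ be a maximal-$tb$ positive $(2,2p+1)$ torus knot, split from $\Lambda\cup J_0$. It has a graded augmentation. Its linearised cohomology has Euler characteristic $tb(T_p)=2p-1$, and so has dimension at least $2p-1$.

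Put $J=J_0\cup T_p$. Let $k$ be its number of components, which does not depend on $p$. Replace each component of $J$ by its $P$-satellite. Then join the $k+1$ components of $\Lambda\cup P(J)$ into a knot $\Lambda'$ by $k$ saddles.

By Lemma 5.1(a), there is a cobordism from $\Lambda$ to $\Lambda'$ made of a cylinder and $k$ discs, joined into one component by $k$ bands. This surface is an annulus, so $\Lambda\prec\Lambda'$.

By Lemma 5.1(b), there is also a cobordism $\Sigma$, consisting of isotopies and $2k$ saddles, from $(\Lambda\cup J^{(1)})\cup J^{(2)}$ to $\Lambda'$. The two indicated sublinks are isotopic to $\Lambda\cup J$ and to $J$. By (L1) and (L2), their union has an augmentation whose linearised cohomology has dimension at least $2p-1$. Since $\dim H_*(\Sigma,\partial_-\Sigma)\le2k$, (L3) gives
$$\operatorname{rk}(\Lambda')\ge2p-1-2k .$$
For large $p$ this exceeds $\operatorname{rk}(\Lambda)$, so $\Lambda'\not\prec\Lambda$ by (2).

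Finally, Theorem A gives knots $\Lambda''$ of infinitely many hyperbolic types with $\Lambda'\prec\Lambda''\prec\Lambda'$. By transitivity, each satisfies $\Lambda\prec\Lambda''\not\prec\Lambda$. ∎

## 6. Proof of Theorem C

For $n\ge2$, take a crossingless front of an unknot with rotation number $n$. Let $K_n$ be its Whitehead double, the satellite with pattern $l_2\sigma_1\sigma_3r_2$.

Cut the companion at the clasp and choose a Maslov potential $\mu$ on the resulting arc. Its values at the two ends differ by $2n$. Giving the upper and lower copies the potentials $\mu+1$ and $\mu$ defines an integer Maslov potential on $K_n$. The two clasp crossings have degrees $2n$ and $-2n$. The remaining crossings, one near each cusp of the companion, have degree $0$.

Switching at all the degree $0$ crossings gives a graded normal ruling, in which parallel strands are paired. So $K_n$ has a graded augmentation $\varepsilon$. There is one generator in degree $2n$ and none in degrees $2n\pm1$. Hence
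$$LCH^{2n}_\varepsilon(K_n)\ne0. \tag{4}$$

Put $A_n=P(K_n)$, with either orientation. For a finite set $I\subset\{2,3,\dots\}$, let $A_I$ be the Legendrian connected sum of the $A_n$ with $n\in I$. Set $A_\emptyset=U$.

**Proposition 6.1.** $A_I\prec A_{I'}$ if and only if $I\subset I'$.

*Proof.* By Lemma 5.1(a), we can create a split copy of $A_n$ bounding a disc, and then form a connected sum by one saddle. Thus $\Lambda\prec\Lambda\#A_n$ for every $\Lambda$. This proves the "if" direction. In particular, each $A_I$ is Lagrangian slice and has rotation number zero.

For a knot $\Lambda$ of rotation number zero, let $D(\Lambda)$ be the set of $n\ge2$ such that $LCH^{2n}_\varepsilon(\Lambda)\neq0$ for some graded augmentation $\varepsilon$. A concordance between such knots has vanishing Maslov class. So by (L3), $\Lambda\prec\Lambda'$ implies $D(\Lambda)\subset D(\Lambda')$. It therefore suffices to prove that $D(A_I)=I$.

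*The inclusion $I\subset D(A_I)$.* Lemma 5.1(b) gives a pair of pants from $K_n^{(1)}\cup K_n^{(2)}$ to $A_n$. Its first homology is generated by the two negative ends, which have rotation number zero. So it has a Maslov potential.

By (L2) and (4), the negative end has a graded augmentation with nonzero cohomology in degree $2n$. By (L3), this cohomology injects into that of $A_n$, because $H_{2-2n}=0$. Thus $n\in D(A_n)\subset D(A_I)$ for each $n\in I$.

*The inclusion $D(A_I)\subset I$.* Let $\mu$ now be a Maslov potential on $K_n$. Give the upper and lower copies in the front of $A_n$ the potentials $\mu+1$ and $\mu$. This extends over $P$, where the four strands created or entering on the left have potentials $\mu+1,\mu,\mu+1,\mu$.

The right cusps, the crossings in $P$ and the crossings near cusps of $K_n$ have degrees in $\{-1,0,1\}$. A crossing of $K_n$ of degree $d$ gives four crossings, of degrees $d-1,d,d,d+1$.

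Connected sums are formed by placing fronts side by side and joining outermost cusps. A first Reidemeister move may be needed to match orientations, and it adds only generators of degrees $0$ and $1$.

So $A_I$ has a front in which every generator has degree within $1$ of $0$ or of $\pm2n$ for some $n\in I$. If $n\ge2$ and $n\notin I$, there is no generator of degree $2n$. Hence $n\notin D(A_I)$. ∎

*Proof of Theorem C.* Label the equivalence classes of $Q$ by distinct integers at least $2$. Let $I(x)$ be the finite set of labels of classes less than or equal to $x$. Then $x\le y$ if and only if $I(x)\subset I(y)$.

Enumerate $Q$. Using Theorem A, choose the knots $\Lambda_x$ in turn, each of a new hyperbolic knot type, with
$$A_{I(x)}\prec\Lambda_x\prec A_{I(x)} .$$
Each $\Lambda_x$ is Lagrangian slice. By Proposition 6.1, $\Lambda_x\prec\Lambda_y$ if and only if $x\le y$. ∎
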